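\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\PP{\mathbb{P}}
\newcommand{\q}{/\!\!/}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Cliff}{Cliff}

\begin{document}

\title{Moduli space of quasi-polarized K3 surfaces of large degree via quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
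We study K3 surfaces through the geometric invariant theory of the quadrics containing them. In every sufficiently large degree, we show that the space of quadrics of a K3 surface with at worst ADE singularities is GIT stable if and only if these quadrics generate its ideal. The period map identifies the resulting moduli space with the complement of the unigonal, hyperelliptic and trigonal Noether--Lefschetz divisors. This extends a theorem of Li and Tian from degree $8$ to all but finitely many degrees. Some degrees have to be excluded: stability fails in every even degree from $10$ to $298$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cF_{2\ell}$ denote the moduli space of pairs $(S,L)$, where $S$ is a complex K3 surface and $L$ is a primitive, big and nef line bundle with $L^2=2\ell$. The period map identifies $\cF_{2\ell}$ with an arithmetic quotient $\Gamma_{2\ell}\backslash\DD$.

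In low degree, a large open part of $\cF_{2\ell}$ can also be constructed by geometric invariant theory (GIT). This is due to Shah in degrees $2$ and $4$ (cf.~\cite{Sh80,Sh81}), and to Li and Tian in degrees $6$ and $8$. In degree $8$, the main theorem of \cite{LT} says that a net of quadrics in $\PP^5$ is stable if it cuts out a surface with at worst ADE singularities, and that the periods of such nets fill the complement of three Noether--Lefschetz (NL) divisors.

This statement makes sense for every $\ell\geq4$. By an \emph{embedded K3 surface} of degree $2\ell$ we mean a K3 surface $X\subset\PP^{\ell+1}$ with at worst ADE singularities, embedded by a complete linear system. The quadrics containing $X$ form its \emph{second Hilbert point}
\[
[X]_2\in Gr\Big(\tbinom{\ell-1}{2},\ H^0(\PP^{\ell+1},\cO(2))\Big).
\]
Stability always refers to the action of $SL_{\ell+2}(\CC)$ and the Pl\"ucker linearization. Let $\cU_{2\ell}$ be the set of points $[X]_2$ for which $\cO_X(1)$ is primitive and the ideal of $X$ is generated by quadrics. Let $D^{2\ell}_d\subset\cF_{2\ell}$ be the NL-divisor along which $\Pic(S)$ contains a class $\beta$ with
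\[
\begin{array}{c|c|c} & L&\beta\\ \hline L&2\ell&d\\ \hline \beta&d&0\end{array}
\]
This is the divisor $D^{2\ell}_{d,1}$ of \cite{LT}, except that we do not require $L$ and $\beta$ to span a primitive sublattice. Our main result is:

\begin{theorem}\label{main}
There is an integer $\ell_0$ such that the following holds for every $\ell\geq\ell_0$.
\begin{enumerate}[(i)]
\item Let $X$ be an embedded K3 surface of degree $2\ell$, whose polarization need not be primitive. Then $[X]_2$ is stable if and only if the ideal of $X$ is generated by quadrics. In the remaining case the quadrics cut out a threefold scroll, and $[X]_2$ is strictly semistable if this scroll is $\PP^1\times\PP^2$ and unstable otherwise.
\item The geometric quotient $\cM_{2\ell}=\cU_{2\ell}/SL_{\ell+2}(\CC)$ is an open subset of the projective GIT quotient $\overline{\cU}_{2\ell}\q SL_{\ell+2}(\CC)$. The period map is an isomorphism from $\cM_{2\ell}$ onto the complement of $D^{2\ell}_1\cup D^{2\ell}_2\cup D^{2\ell}_3$ in $\Gamma_{2\ell}\backslash\DD$.
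\end{enumerate}
\end{theorem}

In view of \cite{LT}, one would like to take $\ell_0=4$. Our second result shows that this is impossible.

\begin{theorem}\label{counter}
For every $\ell$ with $5\leq\ell\leq149$, the set $\cU_{2\ell}$ contains an unstable point.
\end{theorem}

\begin{remark}
Thus $\ell_0\geq150$. The value of $\ell_0$ given by our proof is enormous, and we do not determine the least one. Li and Tian also compare their GIT compactifications with Looijenga's. We make no such comparison here.
\end{remark}

The closest earlier result in arbitrary degree is due to Farkas and Rim\'anyi \cite{FR}: the point $[X]_2$ is \emph{semistable} if $X$ lies on no quadric of rank at most $4$. This hypothesis excludes, among others, all the divisors $D^{2\ell}_d$ with $1\leq d\leq\ell$, and they expected semistability to fail for NL-special surfaces. By Theorem \ref{main}, in large degree it can fail for an embedded surface only along $D_3^{2\ell}$. Other results concern Chow points, or $m$-th Hilbert points with $m\gg0$. Morrison \cite{Mo} treated Picard number one in degree at least $12$. High multiples of a polarization were treated by Donaldson \cite{Do} for smooth surfaces, and recently by Li \cite{Li} for surfaces with ADE singularities.

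Our proof uses weighted flags of linear systems, following Mumford \cite{Mu}, Gieseker \cite{Gi} and Morrison. From \cite{Gi} and \cite{Li} we also take the idea that Clifford's inequality can be nearly sharp for only a few members of a flag. For the second Hilbert point, intersection numbers have to be replaced by dimensions of products of incomplete linear systems, and we estimate these by Castelnuovo's method. Sections 2 and 3 contain the general estimates. Stability is proved in Section 4 when there is no pencil of small degree, and in Section 5 when there is one. The two theorems are proved in Sections 6 and 7. Our treatment of scrolls and of double covers of del Pezzo surfaces is modelled on that of trigonal and bielliptic curves by Fedorchuk and Jensen \cite{FJ}.

\section{Linear systems on K3 surfaces}

\subsection{Projective models}
We use the following results of Saint-Donat.

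\begin{proposition}[\cite{SD}]\label{SD}
Let $L$ be a big and nef line bundle on a smooth K3 surface $S$, with $L^2\geq12$. Then $|L|$ is base point free and birational if and only if there is no elliptic pencil $|E|$ with $L\cdot E\leq2$. In this case the image is a projectively normal embedded K3 surface. Its ideal is generated by quadrics if and only if there is no elliptic pencil with $L\cdot E=3$.
\end{proposition}

Given an embedded K3 surface $X$ of degree $2\ell$, we write $S$ for its minimal resolution and $L$ for the pullback of $\cO_X(1)$. We put
\[
V=H^0(S,L),\qquad n=\dim V=\ell+2.
\]
Then $L^2=2n-4$, and $\Sym^2V$ maps onto $H^0(S,2L)$, which has dimension $4n-6$.

\subsection{Terminology and notation}
A \emph{system} is a nonzero space of sections of a line bundle on $S$ or on a smooth projective curve. For systems $A,B$ we put $a=\dim A$ and $b=\dim B$. We write $AB$ for the span of the products, and $A_Z$ for the restriction of $A$ to a subscheme $Z$. A system is \emph{birational} if the map it defines is birational onto its image.

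A \emph{pencil} on $S$ is a morphism with connected fibres from a blow-up of $S$ onto a smooth curve, which must be $\PP^1$. Its general fibre $P$ has positive genus, as $S$ is not uniruled. The \emph{degree} of the pencil is $L\cdot P$, and the \emph{rank} of $A$ over it is $\dim A_P$. The \emph{width} $\wid(A)$ is the least rank of $A$ over all pencils. Note that $\wid(A)\leq a$.

\subsection{Castelnuovo's method}
\begin{lemma}\label{points}
Let $\Gamma$ be a finite spanning set in linearly general position in $\PP^{\alpha-1}$, and let $A\subset\CC^\Gamma$ be the space of linear forms. If $U\subset\CC^\Gamma$ has no common zero, then $\dim AU\geq\min(|\Gamma|,\alpha+\dim U-1)$.
\end{lemma}
\begin{proof}
Choose a set $T_1$ of $\dim U$ points to which $U$ restricts isomorphically, and a set $T_2$ of $\min(\alpha-1,|\Gamma|-\dim U)$ further points. Multiplying $U$ by a linear form which vanishes on $T_2$ and nowhere on $T_1$, we get all functions on $T_1\cup T_2$ supported on $T_1$. Multiplying $A$ by a nowhere vanishing element of $U$, we get arbitrary values on $T_2$.
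\end{proof}

Let $A$ be a birational system on $S$. Choose a blow-up $Y\to S$ on which its moving part $M$ is base point free, and set
\[
\df(A)=M^2-2a+4.
\]
Take general $x,x'\in A$. Let $C\in|M|$ be the smooth irreducible curve defined by $x$, and let $\Gamma\subset C$ be the set of $M^2$ points defined by $x'$. Then $\dim A_C=a-1$, $\dim A_\Gamma=a-2$, and $\Gamma$ is in linearly general position (cf.~\cite[Chapter III]{ACGH}). For a system $B\supset A$, the space $xB$ vanishes on $C$ and $x'B_C$ vanishes on $\Gamma$. Hence
\begin{equation}\label{cast}
\dim AB\geq b+\dim B_C+\dim A_\Gamma B_\Gamma .
\end{equation}
If $A$ is any system whose image is a surface $\Sigma$, the same count on $\Sigma$ and Lemma \ref{points} give
\begin{equation}\label{cast2}
\dim A^2\geq 2a-1+\min(\deg\Sigma,\,2a-5).
\end{equation}

\begin{lemma}\label{noether}
If $A$ is a birational system on $S$, then $\df(A)\geq0$ and $\dim A^2\geq4a-6$. Suppose that $\dim A^2=4a-6$, $a\geq8$ and $\wid(A)\geq4$. Then, after removing its fixed divisor, $A=H^0(S,D)$ for a base point free divisor $D$ with $D^2=2a-4$.
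\end{lemma}
\begin{proof}
Since $K_C-M|_C=K_Y|_C$ is effective, Clifford's theorem gives $\df(A)\geq0$. The bound on $\dim A^2$ follows from \eqref{cast2}.

Suppose that equality holds. Then $\Gamma\subset\PP^{a-3}$ imposes $2a-5$ conditions on quadrics. Moreover, equality in \eqref{cast} means that each quadric through $\Gamma$ lifts to a quadric through the image $\Sigma$ of $S$. If $\df(A)\geq1$, then $|\Gamma|\geq2(a-3)+3$, so by Castelnuovo's lemma the quadrics through $\Gamma$ cut out a rational normal curve (cf.~\cite[Chapter III, \S2]{ACGH}). The intersection of the quadrics through $\Sigma$ therefore has a three-dimensional component of degree $a-3$, which contains the general $\Gamma$ and hence $\Sigma$. As $a\geq8$, this threefold of minimal degree is a scroll of planes \cite{EH}. Its ruling gives $\wid(A)\leq3$, a contradiction.

Thus $\df(A)=0$. The special series $|M|_C|$ is birational, so the equality case of Clifford's theorem gives $M|_C=K_C$. Then $K_Y\cdot M=0$, and $M$ is the pullback of a base point free divisor $D$ on $S$. Finally, $h^0(D)=D^2/2+2=a$.
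\end{proof}

\begin{lemma}\label{wide}
There is an absolute integer $\rho_0\geq16$ with the following property. If $\wid(A)>\rho_0$, then the image of $A$ is a surface of degree greater than $1.6a+1$, and $\dim A^2>3.6a$.
\end{lemma}
\begin{proof}
We may assume that $a$ is large, because $a\geq\wid(A)$. If the image is a curve, then $\wid(A)=1$. Suppose that it is a surface of degree at most $1.6a+1$, and let $H$ be a general hyperplane section on a resolution $\Sigma$ of it. By Clifford's theorem $H|_H$ is nonspecial. Riemann--Roch and adjunction give
\[
-K_\Sigma\cdot H\geq2a-2-H^2\geq0.4a-3.
\]
By the theorem of Miyaoka and Mori \cite[Theorem 5]{MM}, every point of $H$ lies on a rational curve $R$ with $H\cdot R\leq4H^2/(-K_\Sigma\cdot H)<17$. So $\Sigma$ has a covering family of irreducible curves $R$ of degree at most $16$. Since $H^2\geq a-2$ is large, the Hodge index theorem gives $R^2=0$. These curves are therefore the fibres of a fibration, and $\wid(A)\leq17$. This proves the first assertion, and the second follows from \eqref{cast2}.
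\end{proof}

\subsection{Layers along a pencil}
Fix a pencil with coordinate $u$, and a general fibre $P=\{u=p\}$. The $j$-th \emph{layer} of a system $A$ is
\[
G_j(A)=\{(u-p)^{-j}x|_P\ :\ x\in A,\ \operatorname{ord}_P(x)\geq j\},\qquad j\geq0.
\]
Clearly $\sum_j\dim G_j(A)=a$ and $G_i(A)G_j(B)\subset G_{i+j}(AB)$. Moreover,
\begin{equation}\label{nested}
A_P=G_0(A)\supset G_1(A)\supset G_2(A)\supset\cdots.
\end{equation}
Indeed, the subspaces of $A$ vanishing to order at least $j+1$ along $P$ form a vector bundle as $p$ varies in an open set. So an element of one of them extends to a family $(u-p)^{j+1}y_p\in A$, and differentiating in $p$ shows that $y_p|_P\in G_j(A)$.

If $A$ has rank $\rho$, its \emph{lengths} $e_1\geq\dots\geq e_\rho$ are defined by $e_i=\#\{j:\dim G_j(A)\geq i\}$. Their sum is $a$. We put $e_i=0$ for $i>\rho$.

\begin{lemma}\label{lengths}
The rank of $A$ over any other pencil is at least $e_1$. If $A\subset V$, then $e_1\leq 2n/(L\cdot P)+1$.
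\end{lemma}
\begin{proof}
There are sections in $A$ vanishing along $P$ to the exact orders $0,1,\dots,e_1-1$. A general fibre of another pencil meets $P$ at a general point, where the restrictions of these sections have distinct orders. This proves the first claim. For the second, $L-(e_1-1)P$ is effective and $L$ is nef.
\end{proof}

\section{Numerical criterion}

\subsection{Set up}
A \emph{weighted flag} on a system $F$ of dimension $f$ is a complete flag $F_k=\langle x_1,\dots,x_k\rangle$ together with real weights $w_1\geq\dots\geq w_f\geq0$. We write
\[
|w|=\sum w_i,\qquad \gamma_k=w_k-w_{k+1},\qquad F^t=\langle x_i:w_i\geq t\rangle,\qquad Q^s=\sum_{w_i+w_j\geq s}F_iF_j .
\]
Give the product $x_ix_j$ the weight $w_i+w_j$. The largest total weight of a linearly independent set of products is
\[
W_F(w)=\int_0^\infty\dim Q^s\,ds .
\]
It depends only on the filtration $F^t$, and it is monotone in this filtration. For systems on $S$ we put
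\[
\mu_F(w)=W_F(w)-8|w|.
\]
By the Hilbert--Mumford criterion \cite{MFK}, $[X]_2$ is stable if and only if $W_V(w)>2(4n-6)|w|/n$, that is,
\begin{equation}\label{HM}
\mu_V(w)+\frac{12}{n}|w|>0,
\end{equation}
for every weighted flag on $V$ with nonconstant weights. It is unstable if the left hand side is negative for some weighted flag. We may always normalize so that $w_1=1$ and $w_n=0$.

If $w_{m+1}\leq t\leq w_m$, we can \emph{cut} the weighted flag at $t$. This gives the weights $w\wedge t=\min(w,t)$ on $F$ and the weights $w-t$ on $F_m$. Splitting the integral at $s=2t$, we get
\begin{equation}\label{cut}
W_F(w)\geq W_F(w\wedge t)+W_{F_m}(w-t).
\end{equation}
The same inequality then holds for $\mu$.

\subsection{The lexicographic basis}
For $k<f$ put
\[
h_k=\dim F_k^2,\qquad r_k=\sum_{j>k}\dim\frac{x_jF_k+F_{j-1}^2}{F_{j-1}^2},\qquad \sigma_k=2h_k+r_k .
\]

\begin{lemma}\label{lex}
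With this notation:
\begin{enumerate}[(1)]
\item If $w_f=0$, then $W_F(w)\geq\sum_{k<f}\gamma_k\sigma_k$ and $|w|=\sum_{k<f}k\gamma_k$.
\item If $k+i\leq f$, then $\sigma_k\geq h_k+h_{k+i}-\binom{i+1}{2}$. In case of equality, $F_jF_k\subset F_{j-1}^2$ for all $j>k+i$.
\item If $F$ is birational and $F_k$ is not, then $r_k\geq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $j$, run through $x_1x_j,\dots,x_jx_j$ in this order, keeping each product that is independent of $F_{j-1}^2$ and of the previous ones. We obtain a basis of $F^2$. It has $h_k$ members with both indices at most $k$, and $r_k$ members with exactly one such index. This gives (1). Among its $h_{k+i}$ members with both indices at most $k+i$, at most $\binom{i+1}2$ have both indices greater than $k$. This gives (2).

For (3), let $\CC(F_j)$ be the field generated by the ratios of elements of $F_j$. There is $j>k$ with $\CC(F_j)\neq\CC(F_{j-1})$, and for any such $j$ we have $x_jF_k\cap F_{j-1}^2=0$.
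\end{proof}

By Lemma \ref{noether}, a birational member $F_k$ of a flag on $S$ satisfies
\begin{equation}\label{base}
\sigma_k\geq8k-9\quad\text{if }k<f,\qquad\qquad \sigma_k\geq8k-6\quad\text{if }k\leq f-3 .
\end{equation}
The criterion \eqref{HM} asks for more than $8k-12k/n$ on average. So we have to gain a bounded amount on the birational members of the flag, and to control the loss on the others.

\subsection{An estimate for curves}
\begin{lemma}\label{curve}
Let $F$ be a birational system of dimension $f$ on a curve of positive genus. Then $\dim F^2\geq2f$. If $f\geq4$, every weighted flag on $F$ satisfies
\[
W_F(w)\geq4|w|+\tfrac1{45}(w_1-w_f)+2(\dim F^2-2f)\,w_f .
\]
\end{lemma}
\begin{proof}
The image is not rational, so $f\geq3$ and its degree is at least $f$. Restricting to a hyperplane section and using Lemma \ref{points}, we get $\dim F^2\geq f+\min(f,2f-3)=2f$.

For the second claim we may subtract $w_f$ from all weights and assume $w_f=0$. Put $\xi=W_F(w)-4|w|$. Counting vanishing orders at a point gives $\dim F_iF_j\geq i+j-1$. By Lemma \ref{lex}, $\sigma_k\geq4k+1$ if $F_k$ is birational, and $\sigma_k\geq5k-2$ if it is not. Also $\sigma_1\geq4$, since the field $\CC(F_j)$ grows at least twice. Hence
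\begin{equation}\label{curve1}
\xi\geq w_3 .
\end{equation}

Let $m=\min(f,5)$. We claim that $\dim F_2F_m\geq6$. This is clear if $m=5$. If $f=4$ and $\dim F_2F=5$, then $F\cap\varphi F$ has codimension one in $F$, where $\varphi=x_2/x_1$. This forces $F=y\langle1,\varphi,\varphi^2,\varphi^3\rangle$ for some $y$, which is not birational. The claim follows.

Write $v=w-w_m$ on $F_m$. Complete each of the sets $\{x_1x_i:i\leq4\}$ and $\{x_1^2,x_1x_2,x_2^2\}$ to six independent products divisible by $x_1$ or $x_2$. We get
\[
W_{F_m}(v)\geq\max(5v_1+3v_2,\ 3v_1+6v_2)\geq\tfrac{21}5(v_1+v_2),
\]
while $4|v|\leq4(v_1+v_2)+8w_3$. Now cut at $w_m$ and apply \eqref{curve1} to $w\wedge w_m$. This gives $\xi\geq w_m+v_1/5-8w_3\geq w_1/5-8w_3$. Together with \eqref{curve1}, we obtain $9\xi\geq w_1/5$.
\end{proof}

Let $A$ be a system on $S$ of rank $\rho\geq4$ over a pencil, and suppose that $G=A_P$ is birational. By \eqref{nested}, $G$ has a basis $y_1,\dots,y_\rho$ with $y_i\in G_j(A)$ for $j<e_i$. Then $y_iy_{i'}$ lies in the first $e_i+e_{i'}-1$ layers of $A^2$. Thus $\dim A^2\geq W_G(e)-\dim G^2$, where the lengths serve as weights. By Lemma \ref{curve},
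\begin{equation}\label{rows}
\dim A^2\geq4a+\tfrac1{45}(e_1-e_\rho)+2(\dim G^2-2\rho)\,e_\rho-\dim G^2 .
\end{equation}

\section{K3 surfaces without pencils of small degree}

In this section, we prove:

\begin{proposition}\label{large}
There is an absolute constant $d_0$ such that, for all sufficiently large $n$, the point $[X]_2$ is stable whenever every pencil on $S$ has degree at least $d_0$.
\end{proposition}

Throughout the section, every pencil has degree at least $d_0$. We will choose constants $K_0,K,N$ in this order. Then $d_0$ is taken large in terms of them, and $n$ is taken large in terms of $d_0$. Put $m_0=\lceil n/50\rceil$. By Lemma \ref{lengths},
\begin{equation}\label{width}
\dim A\leq\frac{3n}{d_0}\wid(A)\qquad\text{for all }A\subset V.
\end{equation}
In particular, every subspace of dimension at least $m_0$ has width at least $d_0/150$.

\subsection{The top of the flag}
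Consider a weighted flag on a system $F$ on $S$, and put $z_k=w_1-w_k$. We first observe that
\begin{equation}\label{plateau}
\text{if } k\leq q/32 \text{ and } w_k-w_q\leq z_q/32,\quad\text{then}\quad\mu_{F_q}(w-w_q)\geq qz_q/2 .
\end{equation}
Indeed, the products $x_1x_i$ show that $W_{F_q}(w-w_q)\geq qz_q$, while the weights $w-w_q$ on $F_q$ have sum at most $kz_q+qz_q/32\leq qz_q/16$.

\begin{lemma}\label{top}
There is an absolute constant $K_0$ with the following property. Let $F\subset V$ be birational of dimension $m\geq m_0$, and take a weighted flag on $F$ with $w_m=0$. Then
\[
\mu_F(w)\geq-K_0z_{m_0}+\sum_{m_0\leq k<m}\gamma_k(\sigma_k-8k).
\]
\end{lemma}
\begin{proof}
Set
\[
\theta=1+360\rho_0,\qquad \Lambda=2\cdot32^{32\theta},\qquad \rho_1=5\Lambda\rho_0,\qquad K_0=720\rho_0\rho_1^2 .
\]
Let $k_0$ be the largest index with $\wid(F_{k_0})\leq\rho_0$. By \eqref{width}, we may assume that $\Lambda k_0<m_0$ and $\wid(F)>\rho_1$. For $k_0<k<m$, Lemmas \ref{wide} and \ref{lex} and \eqref{base} give
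\begin{equation}\label{after}
\sigma_k-8k\geq\begin{cases}-9&\text{if $F_k$ is birational},\\ k/5&\text{otherwise}.\end{cases}
\end{equation}
For $k\leq k_0$ we only use $\sigma_k-8k\geq-8k_0$. If $8k_0\leq K_0$, the lemma follows from Lemma \ref{lex}(1). So assume $k_0>90\rho_0\rho_1^2$. We claim that
\begin{equation}\label{gain}
\sigma_k-8k\geq\frac{k_0}{45\rho_0}\qquad\text{for }k_0<k\leq\Lambda k_0 .
\end{equation}

By \eqref{after}, we may suppose that $F_k$ is birational. Fix a pencil over which $F_{k_0}$ has rank at most $\rho_0$. Let $\rho$ and $e_i$ be the rank and the lengths of $F_k$ over it. Then $\rho>\rho_0$ and $e_1\geq k_0/\rho_0$. The first $e_1$ layers of $F_k^2$ have dimension at least $\rho$. So if $\rho\geq\rho_1$, then $h_k\geq\rho e_1\geq5k$, and \eqref{gain} holds.

Now let $\rho<\rho_1$ and $G=(F_k)_P$. We show that $r_k\geq e_\rho$ if $\dim G^2=2\rho$. Let $j>k$ be the first index at which the rank increases, which exists since $\wid(F)>\rho_1$. Put $y=x_j|_P$. By Lemma \ref{curve}, $\dim(G+\CC y)^2\geq2\rho+2$, so $yG\not\subset G^2$. Every layer of $F_{j-1}^2$ lies in $G^2$ by \eqref{nested}, whereas the first $e_\rho$ layers of $x_jF_k$ equal $yG$. Hence $x_jF_k+F_{j-1}^2$ exceeds $F_{j-1}^2$ in at least $e_\rho$ layers, and $r_k\geq e_\rho$.

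Whether or not $\dim G^2=2\rho$, it now follows from \eqref{rows} that $\sigma_k-8k\geq2e_1/45-2\rho_1^2$. This proves \eqref{gain}.

If $z_{\Lambda k_0}\geq\theta z_{k_0+1}$, then
\[
\sum_{k<\Lambda k_0}\gamma_k(\sigma_k-8k)\geq-8k_0z_{k_0+1}+\frac{k_0}{45\rho_0}(z_{\Lambda k_0}-z_{k_0+1})\geq0,
\]
and we conclude by \eqref{after}. Otherwise, one of the numbers $q=2\cdot32^ik_0$ with $1\leq i\leq32\theta$ satisfies
\[
w_{q/32}-w_q\leq\frac{z_{\Lambda k_0}}{32\theta}\leq\frac{z_{k_0+1}}{32}\leq\frac{z_q}{32}.
\]
By \eqref{cut} and \eqref{plateau}, $\mu_F(w)\geq\mu_F(w\wedge w_q)\geq\sum_{k\geq q}\gamma_k(\sigma_k-8k)$. Again we conclude by \eqref{after}.
\end{proof}

\subsection{Products of nearby systems}
We recall Serrano's theorem \cite[Theorem 3.1]{Se}. If $C$ is a smooth irreducible curve on a smooth projective surface and $C^2>(e+1)^2$, then every morphism $C\to\PP^1$ of degree $e$ extends to the surface.

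Let $A$ be birational, and let $C\subset Y$ be as in Section 2, with gonality $e$. If $C^2>(e+1)^2$, the extended morphism gives $\wid(A)\leq e+1$. If not, then $\wid(A)\leq a\leq C^2/2+2\leq(e+1)^2$. In both cases,
\begin{equation}\label{gon}
\wid(A)\leq(\gon(C)+1)^2 .
\end{equation}
So for $A\subset V$ with $a\geq m_0$, the gonality of $C$ is as large as we wish once $d_0$ is large.

\begin{lemma}\label{product}
Fix $N$, and let $d_0$ and $n$ be large. Let $A\subset B\subset V$, where $A$ is birational, $a\geq m_0$ and $b-a\leq3N$. Then
\[
\dim AB\geq2a+2b-6+\min\Big(\df(A),\ \frac{b-a}2\Big).
\]
\end{lemma}
\begin{proof}
Let $(A',B',\Delta)$ stand for either $(A,B,C)$ or $(A_C,B_C,\Gamma)$, so that $\Delta$ is the moving divisor of a general $x\in A'$. Put
\[
\Psi=\{y/x\ :\ y\in B',\ y|_\Delta=0\}.
\]
We claim that $\Psi$ restricts injectively to $\Delta$, and that $\Psi_\Delta A'_\Delta\subset B'_\Delta$.

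For $i\geq1$, the subspaces of $B'$ vanishing on $i\Delta$ form a vector bundle as $x$ varies in an open set. So given $y=\psi x^i$ in such a subspace and $\dot x\in A'$, we can deform $y$ along $x+\varepsilon\dot x$ and differentiate. We get
\begin{equation}\label{deriv}
i\psi x^{i-1}\dot x+\dot\psi x^i\in B',
\end{equation}
with $\dot\psi$ regular at the generic points of $\Delta$. The case $i=1$ is the desired inclusion. If injectivity fails, there is such a $y$ with $i\geq2$ and $\psi|_\Delta\neq0$. The monodromy is transitive on the components of $\Delta$, so we may take $\psi$ nonzero on each of them. Then $y$ and the elements \eqref{deriv} span a subspace of dimension at least $\dim A'$ in the kernel of $B'\to B'_\Delta$. But this kernel has dimension at most $b-a+1\leq3N+1$. The claim follows.

Apply the claim with $\Delta=C$. If $\dim\Psi\geq2$, there is a nonconstant function $\varphi$ on $C$ with $\varphi A_C\subset B_C$. By induction on $i$, the space $\{z:z,\varphi z,\dots,\varphi^iz\in A_C\}$ has codimension at most $3Ni$ in $A_C$. It is nonzero for $i=\lfloor(a-2)/(3N)\rfloor$, so $i\deg\varphi\leq M^2\leq2n$. Thus $\gon(C)\leq400N$, contradicting \eqref{gon}. Hence $\dim B_C=b-1$.

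Now apply the claim with $\Delta=\Gamma$. Here $1\in\Psi$ and $\dim\Psi=b-1-\dim B_\Gamma$. Lemma \ref{points} gives $\dim B_\Gamma\geq\min(M^2,\ a+b-4-\dim B_\Gamma)$. Therefore $\dim B_\Gamma\geq\min(M^2,\ \frac{a+b}2-2)$. By Lemma \ref{points} again,
\[
\dim A_\Gamma B_\Gamma\geq\min\Big(M^2,\ 2a-5+\frac{b-a}2\Big).
\]
The lemma follows from \eqref{cast}.
\end{proof}

The next lemma is a version, uniform in the degree, of a counting argument in \cite[\S3.4]{Li}.

\begin{lemma}\label{density}
For every integer $K\geq1$ there is $N\geq4K$ such that the following holds for large $d_0$ and $n$. Among at most $N$ consecutive members $F_a$ of a flag in $V$, all birational and with $a\geq m_0$, at most $N/4$ have $\df(F_a)<2K$.
\end{lemma}
\begin{proof}
Suppose that $\df(F_a)<2K$, and use the notation of Section 2 for $A=F_a$. If $h^1(M|_C)\geq2$, then $\Cliff(C)<2K$. This contradicts \eqref{gon}, because $\gon(C)\leq\Cliff(C)+3$ by \cite[Theorem 2.3]{CM}. So $h^1(M|_C)=1$, and Riemann--Roch gives
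\[
a-1\leq h^0(M|_C)=\tfrac12(M^2-K_Y\cdot M)+1 .
\]
Thus $K_Y\cdot M<2K$. Let $B_a$ be the fixed divisor of $F_a$ on $S$, so that $D_a=L-B_a$ is nef. If $m_i$ are the multiplicities of the base points, including the infinitely near ones, then $K_Y\cdot M=\sum m_i$ and $D_a^2=M^2+\sum m_i^2$. Hence
\[
0\leq D_a^2-(2a-4)\leq K_1:=2K+4K^2 .
\]
In particular, one divisor $B_a$ occurs for at most $K_1$ such indices.

Take $N\geq4K_1$, and suppose that there are more than $N/4$ such indices. Let $a$ be the first and $a'$ the last, and put $Z=B_a-B_{a'}$. The fixed divisors decrease along the flag, so $Z$ is effective and its coefficients have sum at least $N/(4K_1)-1$. Since $Z\cdot(D_a+D_{a'})=D_{a'}^2-D_a^2\leq3N$, we have
\[
Z\cdot D_a\leq3N,\qquad -Z^2=Z\cdot D_a-Z\cdot D_{a'}\leq3N .
\]

If the support of $Z$ is negative definite, it is an ADE configuration of at most $19$ curves. There are finitely many such lattices, so $-Z^2\geq c\,(N/(4K_1)-1)^2$ for an absolute $c>0$. This is impossible for large $N$.

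Otherwise, the support contains a curve of nonnegative square, or a configuration of $(-2)$-curves whose dual graph contains an extended Dynkin diagram. So it carries a divisor $Z'>0$ with $Z'^2\geq0$ and all coefficients at most $6$. Then $h^0(Z')\geq2$ and $D_a\cdot Z'\leq18N$. Hence $\wid(F_a)\leq18N+1$, which contradicts \eqref{width} for large $d_0$.
\end{proof}

\begin{lemma}\label{middle}
Let $K$ and $N$ be as in Lemma \ref{density}, and let $d_0$ and $n$ be large. Take a weighted flag on a subspace $F\subset V$ of dimension $q$. Suppose that $F_m$ is birational for some $m$ with $m_0\leq m\leq q-3N$, that $w_1=\dots=w_m$, and that $w_k=0$ for $k>q-3N$. Then $\mu_F(w)\geq(2K-12)w_1$.
\end{lemma}
\begin{proof}
For $1\leq a\leq q-3N$, put $\kappa_a=K$ if $a\leq m-K$, or if $a\geq m$ and $\df(F_a)\geq2K$. Put $\kappa_a=0$ otherwise. By Lemma \ref{density}, $\kappa_a=K$ for at least half of any $N$ consecutive indices.

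Fix an integer $u$ with $2N\leq u<3N$, and let $b=a+u-\kappa_a$. By Lemma \ref{product},
\[
\dim F_{\max(a,m)}F_{\max(b,m)}\geq2a+2b-6+2\kappa_a=4a+2u-6 .
\]
This space lies in $Q^s$ for $s=w_a+w_b$. Also $\dim Q^{2w_1}\geq4m-6\geq2u-6$, as we may assume $m\geq3N$. Therefore
\begin{align*}
W_F(w)&\geq2(2u-6)w_1+4\sum_{a}(w_a+w_{a+u-\kappa_a})\\
&=8|w|-12w_1+4\sum_a(w_{a+u-\kappa_a}-w_{a+u}),
\end{align*}
where we used $\sum_aw_{a+u}=|w|-uw_1$. The gap $\gamma_k$ vanishes unless $m\leq k\leq q-3N$. For such $k$, its coefficient in the last sum is the number of $i\in\{1,\dots,K\}$ with $\kappa_{k-u+i}=K$. The average of this number over the $N$ values of $u$ is at least $K/2$. Since $\sum\gamma_k=w_1$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{large}}
Choose $K$ with $K':=2K-12\geq32(K_0+1)$, and choose $N$ as in Lemma \ref{density}. Take a weighted flag on $V$ with $w_1=1$ and $w_n=0$.

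If $k\geq0.7n$, then $F_k$ is birational. For otherwise Lemma \ref{wide} would give $L^2\geq M^2>3.2k>2n$, where $M$ is its moving part. Let $m\leq\lceil0.7n\rceil$ be the least index $\geq m_0$ for which $F_m$ is birational. By the pigeonhole principle, there is $q\in[5n/6,n]$ with $w_{q-3N}-w_q=O(1/n)$. We have $\mu_V(w\wedge w_q)\geq-9w_q$ by \eqref{base}, and $12|w|/n\geq10w_q$. Cutting at $w_q$ gives
\[
\mu_V(w)+\frac{12}n|w|\geq w_q+\mu_{F_q}(w-w_q).
\]
It therefore suffices to show that $\mu_{F_q}(w-w_q)\geq1-w_q-O(1/n)$.

If $w_{m_0}-w_q\leq(1-w_q)/32$, this follows from \eqref{plateau}. Otherwise, cut again at the index $m$. For $m_0\leq k<m$ the system $F_k$ is not birational, so $\sigma_k-8k\geq k/5\geq K'$ by \eqref{after}. Lemma \ref{top} gives
\[
\mu_{F_m}(w-w_m)\geq-K_0(1-w_{m_0})+K'(w_{m_0}-w_m).
\]
The other piece has the weights $(w\wedge w_m)-w_q$ on $F_q$. Replacing the last $3N$ of them by zero does not increase $W$, and it changes their sum by $O(1/n)$. So by Lemma \ref{middle} this piece contributes at least $K'(w_m-w_q)-O(1/n)$. In total,
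\[
\mu_{F_q}(w-w_q)\geq K'(w_{m_0}-w_q)-K_0(1-w_q)-O(1/n)\geq1-w_q-O(1/n).
\]
This proves the proposition. \qed

\section{K3 surfaces with an elliptic pencil of small degree}

We now treat the surfaces left out by Proposition \ref{large}.

\begin{proposition}\label{small}
Fix $d\geq4$. For all sufficiently large $n$, the point $[X]_2$ is stable whenever $S$ has an elliptic pencil $|E|$ with $L\cdot E=d$.
\end{proposition}

In this section, implied constants depend only on $d$. Layers are taken along a general fibre $E$, so the layers of $F\subset V$ lie in the $d$-dimensional space $H=H^0(E,L)$. We put
\[
\delta(F)=e_1(F)-e_d(F)=\#\{j:0\neq G_j(F)\neq H\}.
\]

\subsection{Weights on the layers}
We first note that $\delta(V)\leq d^2+d$. Indeed, suppose that $Z\in|L-jE|$, and write $Z=Z_h+Z_v$ for its horizontal and vertical parts. Then $Z\cdot Z_v=L\cdot Z_v\geq0$. Since $Z_h$ is a sum of at most $d$ irreducible curves, $Z\cdot Z_h\geq Z_h^2\geq-2d^2$. Thus $L^2-2jd\geq-2d^2$. This gives $e_1(V)\leq n/d+d+1$, and $\delta(V)\leq de_1(V)-n\leq d^2+d$.

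Take a weighted flag on $F\subset V$, and put $e=e_d(F)$. For $j<e$, the spaces $G_j(F^t)$ form a filtration of $H$. Let $\omega_j$ be its sequence of weights, and let $\alpha_j$ and $\beta_j$ be the smallest and the largest of them. By \eqref{nested}, both are nonincreasing in $j$. At most $\delta(F)$ further layers of $F$ are nonzero, so
\begin{equation}\label{compare}
\begin{gathered}
0\leq|w|-\sum_{j<e}|\omega_j|\leq d\,\delta(F)w_1,\\
0\leq\int_0^{w_1}\delta(F^t)\,dt-\sum_{j<e}(\beta_j-\alpha_j)\leq\delta(F)w_1 .
\end{gathered}
\end{equation}

\begin{lemma}\label{layers}
Every weighted flag on $F\subset V$ satisfies
\[
\mu_F(w)\geq\frac2{45}\int_0^{w_1}\delta(F^t)\,dt-O\big((1+\delta(F))w_1\big).
\]
\end{lemma}
\begin{proof}
By \eqref{nested}, the layers of $Q^s$ with index $2j$ and, if $j\geq1$, with index $2j-1$ contain $\sum_{t+t'\geq s}G_j(F^t)G_j(F^{t'})$. Since $W_H(\omega_0)\leq4dw_1$, it follows that
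\[
W_F(w)\geq2\sum_{j<e}W_H(\omega_j)-4dw_1 .
\]
By Lemma \ref{curve}, $W_H(\omega_j)\geq4|\omega_j|+(\beta_j-\alpha_j)/45$. Now use \eqref{compare}.
\end{proof}

Put $R=4900$ and $n'=n-6R-2$.

\begin{lemma}\label{shape}
Take a weighted flag on $V$ with $w_1=1$, $w_n=0$ and $\mu_V(w)\leq0$. Then:
\begin{enumerate}[(1)]
\item $\int_0^1\delta(F^t)\,dt=O(1)$;
\item $|w|/n\geq(1+w_{n'})/2-O(1/n)$;
\item for large $n$, we have $e_d(F^t)\geq5$ whenever $t\leq1-O(n^{-1/2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Lemma \ref{layers}. With \eqref{compare}, it gives $|w|=d\sum_{j<e}\alpha_j+O(1)$, where $e=e_d(V)=n/d+O(1)$.

For $0\leq k\leq2e-2$, the $k$-th layer of $V^2$ is the $2d$-dimensional space $H^2$, filtered by the $G_k(Q^s)$. All its weights are at least $2\alpha_{\lceil k/2\rceil}$. If $k=i+j$ with $i,j<e$, then $d$ of them are at least $\beta_i+\alpha_j$, as one sees by multiplying $H$ by a section of weight $\beta_i$. Fix $J$ with $1\leq J<e$. Use $(i,j)=(0,k)$ for $1\leq k\leq J$, and $(i,j)=(J,k-J)$ for $J<k\leq2J$. Since $\beta_0=1$, we obtain
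\[
W_V(w)\geq8d\sum_{j<e}\alpha_j-4d+d\Big(J+J\beta_J-2\sum_{j=1}^J\alpha_j\Big).
\]
As $\mu_V(w)\leq0$, there is a constant $c\geq0$, depending only on $d$, such that
\begin{equation}\label{concave}
J(1+\beta_J)\leq2\sum_{j=1}^J\alpha_j+2c\qquad\text{for }1\leq J<e .
\end{equation}

Take $J=\min(e,\lceil n'/d\rceil)-1$. The $J$-th layer of $F_{n'}$ is nonzero, so $\beta_J\geq w_{n'}$. Then \eqref{concave} gives (2).

For (3), put $T_J=\sum_{j=1}^J(1-\alpha_j)-c$. Since $\beta_J\geq\alpha_J$, \eqref{concave} gives $2T_J\leq J(T_J-T_{J-1})$. So $T_J/(J(J-1))$ is nondecreasing for $J\geq2$, and hence at most $1/(e-2)$. For $j=\lfloor\sqrt e\rfloor$ we get $j(1-\alpha_j)\leq T_{2j}+c=O(1)$. Finally, $e_d(F^t)>j$ whenever $t\leq\alpha_j$.
\end{proof}

\subsection{The equality case}
Lemma \ref{shape}(2) shows that the bound $8k-6$ in \eqref{base} is exactly on the borderline of \eqref{HM}. We now improve it. The improvement comes from the fact that every fibre of $|E|$ has a component of multiplicity one.

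Fix a flag on $V$ and an index $m$ with $e_d(F_m)\geq5$. By Lemma \ref{lengths}, every subspace containing $F_m$ has width at least $4$. If $k\geq m$, then $k\geq5d$, and $h_k\geq4k-2d$ by \eqref{rows}. So $\sigma_k\geq9k-4d>8k$ if $F_k$ is not birational. Thus \eqref{base} holds for all $k\geq m$. We call an index $k$ \emph{tight} if $m\leq k\leq n-3$ and $\sigma_k=8k-6$.

\begin{lemma}\label{tight}
Let $k$ be tight.
\begin{enumerate}[(1)]
\item If $k+4\leq n$, there is a subspace $F'$ with $F_{k+2}\subsetneq F'\subsetneq F_{k+4}$ and $\dim F'^2\geq4k+7$.
\item The indices $k,k+3,\dots,k+6R$ are not all tight.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B_j$ be the fixed divisor of $F_j$ on $S$. The system $F_k$ is birational. By Lemma \ref{noether}, an intermediate subspace $F'$ with $\dim F'^2\leq4k+6$ equals $H^0(L-B)$ for some divisor $B$ with $0\leq B\leq B_{k+2}$. There are only finitely many such $B$, and (1) follows.

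By Lemmas \ref{lex}(2) and \ref{noether}, tightness of $k$ implies that
\[
F_k=H^0(L-B_k),\qquad (L-B_k)^2=2k-4,\qquad B_j+B_k\geq2B_{j-1}\ \text{ for }j\geq k+4 .
\]
If a curve has the same coefficient in $B_{k+3}$ as in $B_k$, the last inequality shows by induction that it has this coefficient in $B_n=0$. Hence \emph{every component of $B_k$ occurs in $B_k-B_{k+3}$}. Note also that $B_k$ is supported in fibres, since $F_k$ restricts onto $H$.

Suppose that (2) fails. Put $k_i=k+3Ri$ and $D_i=L-B_{k_i}$ for $i=0,1,2$. For $i=1,2$, put $Z_i=B_{k_{i-1}}-B_{k_i}$. Every component of $B_{k_i}$ has coefficient at least $R$ in $Z_i$. The $D_i$ are nef, so
\begin{equation}\label{6R}
Z_i\cdot(D_{i-1}+D_i)=6R,\qquad -Z_i^2\leq6R .
\end{equation}

Since $F_{k_2}\neq V$, there is a fibre $\sum m_\nu\Theta_\nu$ containing a component of $B_{k_2}$. It has at most $20$ components, all $m_\nu\leq6$, and some $m_\nu=1$ (cf.~\cite[Chapter 11]{Hu}). Write the part of $Z_i$ in this fibre as $\sum z_{i\nu}m_\nu\Theta_\nu$. Its square is
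\[
-\sum_{\nu<\nu'}(z_{i\nu}-z_{i\nu'})^2m_\nu m_{\nu'}\,\Theta_\nu\cdot\Theta_{\nu'},
\]
and this is at least $Z_i^2\geq-6R$. The fibre is connected, so the Cauchy--Schwarz inequality gives
\[
|z_{i\nu}-z_{i\nu'}|\leq\sqrt{19\cdot6R}<770\qquad\text{for all }\nu,\nu'.
\]
Some $z_{2\nu}$ is at least $R/6>770$, so all the $z_{2\nu}$ are positive. Thus every component of the fibre occurs in $B_{k_1}$, including one of multiplicity one. For that component $z_{1\nu}\geq R$. Hence all $z_{1\nu}\geq R-770$, and
\[
Z_1\cdot(D_0+D_1)\geq2d(R-770)\geq8(R-770)>6R .
\]
This contradicts \eqref{6R}.
\end{proof}

\begin{lemma}\label{margin}
Put $\varepsilon_0=10^{-2R-1}$. If $w_1=\dots=w_m$ and $w_n=0$, then
\[
\mu_V(w)\geq-6w_1-3w_{n'}+\varepsilon_0(w_1-w_{n'}).
\]
\end{lemma}
\begin{proof}
Put $\xi=\mu_V(w)+6w_1+3w_{n-2}$. Let $I_i$ be the set of $k\geq m$ such that $k+3i\leq n-3$ and $k+3i$ is the first index among $k,k+3,\dots$ which is not tight. Put $g_i=\sum_{k\in I_i}\gamma_k$. By Lemma \ref{lex}(1) and \eqref{base}, $\xi\geq g_0$.

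Let $i\geq1$, and let $I$ consist of the elements of $I_i$ of one parity. For every $k\in I$, replace $F_{k+3}$ by the subspace $F'$ of Lemma \ref{tight}(1), and lower $w_{k+3}$ to $w_{k+4}$. By the parity condition, the subspaces and weights with index $k$, $k+2$ or $k+4$, for $k\in I$, are unchanged. The new filtration is contained in the old one, so $W_V$ does not increase. The sum of the weights drops by $\sum_{k\in I}\gamma_{k+3}$, and $w_1$ and $w_{n-2}$ stay the same.

The new flag still satisfies \eqref{base} from $m$ on. For $k\in I$ it has $\sigma_k\geq8k-5$ by Lemma \ref{lex}(2), and its $k$-th gap is at least $\gamma_k$. Applying Lemma \ref{lex}(1) to it, we get
\[
\xi\geq\sum_{k\in I}(\gamma_k-8\gamma_{k+3}).
\]
Adding the two parities gives $2\xi\geq g_i-8g_{i-1}$. By induction, $g_i\leq10^i\xi$.

By Lemma \ref{tight}(2), every $k$ with $m\leq k<n'$ lies in one of $I_0,\dots,I_{2R}$. Hence $w_1-w_{n'}\leq\xi/\varepsilon_0$. Since $w_{n-2}\leq w_{n'}$, the lemma follows.
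\end{proof}

\subsection{Proof of Proposition \ref{small}}
Suppose that a weighted flag with $w_1=1$ and $w_n=0$ violates \eqref{HM}. Then Lemma \ref{shape} applies. Let $c'$ be the bound in its part (1), and fix $\eta\in(0,1/2)$. There is $\tau\in[\eta\exp(-c'/\eta),\eta]$ with $\tau\,\delta(F^{1-\tau})\leq\eta$, since otherwise the integral would exceed $c'$. Put $t=1-\tau$. If $n$ is large in terms of $d$ and $\eta$, then $e_d(F^t)\geq5$ by Lemma \ref{shape}(3).

Cut the flag at $t$, and put $b=\min(t,w_{n'})$. Lemmas \ref{layers} and \ref{margin} give
\[
\mu_{F^t}(w-t)\geq-O(\eta),\qquad \mu_V(w\wedge t)\geq-6t-3b+\varepsilon_0(t-b).
\]
By Lemma \ref{shape}(2), $12|w|/n\geq6+6b-O(1/n)$. Adding up,
\[
\mu_V(w)+\frac{12}n|w|\geq3b+\varepsilon_0(t-b)-O(\eta)-O(1/n)\geq\frac{\varepsilon_0}2-O(\eta)-O(1/n).
\]
This is positive for small $\eta$ and large $n$, a contradiction. \qed

\section{Image of the period map}

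\noindent{\bf Proof of Theorem \ref{main}.}
(i). Suppose that the ideal of $X$ is generated by quadrics. If every pencil has degree at least $d_0$, then Proposition \ref{large} applies. Otherwise $S$ contains an irreducible moving curve $E$ with $d=L\cdot E<d_0$. For $2\ell>d_0^2$, the Hodge index theorem gives $E^2=0$, so $|E|$ is an elliptic pencil. By Proposition \ref{SD}, $d\geq4$. There are finitely many such $d$, so Proposition \ref{small} shows that $[X]_2$ is stable once $\ell$ exceeds an absolute bound.

Suppose now that the ideal is not generated by quadrics. Then there is an elliptic fibration $\pi:S\to\PP^1$ whose general fibre is embedded as a plane cubic. Write $\pi_*L=\bigoplus_{i=1}^3\cO(e_i-1)$, with $e_1\geq e_2\geq e_3\geq1$ and $\sum e_i=n$. The planes of the cubics sweep out a scroll $T\supset X$. It imposes $h^0(\Sym^2\pi_*L)=4n-6$ conditions on quadrics, so $X$ and $T$ lie on the same quadrics. The stabilizer of $T$ is infinite, and hence $[X]_2$ is not stable.

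If $e_1=e_2=e_3$, then $T=\PP^1\times\PP^2$ and the stabilizer acts irreducibly on $V$. By Kempf's theorem \cite{Ke}, the stabilizer of an unstable point lies in a proper parabolic subgroup. So $[X]_2$ is semistable. Otherwise $e_1>n/3$. Give weight $1$ to the sections of the first summand and weight $0$ to those of the other two. Then $W_V(w)=5e_1+n-4$, and
\[
\mu_V(w)+\frac{12}n|w|=(n-4)\Big(1-\frac{3e_1}n\Big)<0 .
\]
So $[X]_2$ is unstable.

(ii). Let $\mathcal H$ be the open subscheme of the Hilbert scheme parametrizing primitively polarized embedded K3 surfaces whose ideal is generated by quadrics. Consider the universal intersection of quadrics over the Grassmannian. The map $X\mapsto[X]_2$ identifies $\mathcal H$ with an open subscheme of one of its flattening strata. So $\cU_{2\ell}\cong\mathcal H$ is locally closed, and by (i) it consists of stable points. It therefore has a geometric quotient $\cM_{2\ell}$, which is open in $\overline{\cU}_{2\ell}\q SL_{\ell+2}(\CC)$ and is the coarse moduli space of these surfaces.

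By the global Torelli theorem and the surjectivity of the period map, $\Gamma_{2\ell}\backslash\DD$ is the coarse moduli space of all primitively polarized K3 surfaces of degree $2\ell$ with ADE singularities (cf.~\cite[Chapters 5 and 6]{Hu}). By Proposition \ref{SD}, $\cM_{2\ell}$ is the open subset where there is no elliptic pencil of degree at most $3$. Such a pencil gives a class $\beta$ with $\beta^2=0$ and $1\leq L\cdot\beta\leq3$. Conversely, such a class has $h^0(\beta)\geq2$. Its moving part has square zero by the Hodge index theorem, so it is a multiple of an elliptic pencil of degree at most $3$. \qed

\section{Unstable K3 surfaces of intermediate degree}

In this section, we prove Theorem \ref{counter}. For each $\ell$ we exhibit a point of $\cU_{2\ell}$ and a weighted flag with $W_V(w)<(8-12/n)|w|$.

\subsection{The cases $5\leq\ell\leq8$}
Let $\Sigma$ be a weak del Pezzo surface of degree $\ell$. Its anticanonical model is projectively normal, with ideal generated by quadrics \cite{HW}. For $f\in H^0(-2K_\Sigma)$, let $X$ be the quadric section $z^2=f$ of the cone over this model. If the curve $f=0$ on $\Sigma$ is at worst nodal, then $X$ is an embedded K3 surface of degree $2\ell$ whose ideal is generated by quadrics. We have
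\[
V=H^0(-K_\Sigma)\oplus\CC z,\qquad V^2=H^0(-2K_\Sigma)\oplus zH^0(-K_\Sigma).
\]
The polarization is primitive for $\ell=5,6,7$, as $\ell$ is squarefree. For $\ell=8$ we take $\Sigma=\mathbb F_1$. Then $L$ is congruent modulo $2$ to the class of an elliptic fibre, so it is again primitive.

For $\ell=6,7,8$, give weight $1$ to $H^0(-K_\Sigma)$ and weight $0$ to $z$. Then
\[
W_V(w)=2(3\ell+1)+(\ell+1)<\frac{(8\ell+4)(\ell+1)}{\ell+2}=\Big(8-\frac{12}n\Big)|w|,
\]
because $\ell^2-5\ell-2>0$.

For $\ell=5$, let $\Sigma$ be the blow-up of $\PP^2$ at four points, exactly three of which lie on a line. Let $\Theta$ be the strict transform of the line. Let $f$ define the sum of $\Theta$ and a general member of the base point free system $|-2K_\Sigma-\Theta|$. Filter $V$ and $V^2$ by the order of vanishing along $\Theta$, giving $z$ the order $1/2$. For $j\geq1$, the nonzero values of $h^0(-K_\Sigma-j\Theta)$ are $5,2$, and those of $h^0(-2K_\Sigma-j\Theta)$ are $15,12,7,3$. So $|w|=15/2$, and
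\[
W_V(w)\leq37+7+3=47<\frac{44}7\cdot\frac{15}2 .
\]

\subsection{The cases $9\leq\ell\leq149$}
Let $S$ be the elliptic K3 surface with affine equation
\[
y^2=x^3+s^7+1 .
\]
The complement of this affine surface in $S$ consists of the zero section and a fibre of type $II^*$ over $s=\infty$. These ten curves form a basis of a unimodular lattice. Let $\deg$ denote the pole order along the component of multiplicity $6$, so that $s,x,y$ have degrees $6,14,21$.

Write $n=\ell+2=11+4q+r$ with $0\leq r\leq3$. Let $V$ be spanned by the $n$ monomials
\[
s^i\ (i\leq p_0),\qquad s^ix\ (i\leq p_1),\qquad s^iy\ (i\leq p_2),\qquad s^ix^2\ (i\leq p_3),
\]
where $i\geq0$ and the $p_j$ are given in Table \ref{tab}.

\begin{table}[ht]
\centering
\caption{Bases of $V$ and $V^2$}\label{tab}
\begin{tabular}{|c|c|c|c|c|}
\hline
$r$&$(p_j-q)$&$(f_j-2q)$&$c_1$&$c_2$\\ \hline
$0$&$(4,2,1,0)$&$(10,7,6,5,4,3,2,1)$&$35$&$73.5$\\ \hline
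$1$&$(5,2,1,0)$&$(11,8,7,6,4,3,2,1)$&$35$&$73$\\ \hline
$2$&$(5,3,1,0)$&$(11,9,7,7,5,4,2,1)$&$34.5$&$74.5$\\ \hline
$3$&$(5,3,2,0)$&$(11,9,8,7,6,5,3,1)$&$34.5$&$74$\\ \hline
\end{tabular}
\end{table}

Put $(u_1,\dots,u_8)=(1,x,y,x^2,xy,x^3,x^2y,x^4)$. Multiplying out, we find that $V^2$ has the basis $s^iu_j$ with $0\leq i<f_j$, except that for $r=3$ the element $s^{4+2q}x^3$ is replaced by $s^{4+2q}y^2$. In particular, $\dim V^2=4n-6$.

The system $V$ is birational. It has rank $4$ over the pencil $s$, and rank at least $4$ over any other pencil, since it contains $1,s,s^2,s^3$. By Lemma \ref{noether} and Proposition \ref{SD}, $V=H^0(S,L)$ defines an embedded K3 surface of degree $2\ell$ whose ideal is generated by quadrics.

The class $L$ is that of the polar divisor of $V$, which is supported on the ten curves above. So its divisibility in $\Pic(S)$ is the greatest common divisor of its coefficients. The zero section has coefficient $4$. If $L$ were divisible by $2$, then $8$ would divide $L^2=2n-4$, so $r=3$. But in that case the largest degree in $V$ is $33+6q$, which is odd. Hence $L$ is primitive.

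Let $\Sigma_1$ and $\Sigma_2$ be the sums of the degrees in the above bases of $V$ and $V^2$. Summing the arithmetic progressions gives
\[
\Sigma_1=\frac{3n^2+51n}4-c_1,\qquad 8\Sigma_1-\Sigma_2=\frac{19n}2+c_2,
\]
with $c_1,c_2$ as in Table \ref{tab}. Give each monomial of $V$ the weight $c-\deg$, for a large constant $c$. The leading forms of our basis of $V^2$ are linearly independent in $\CC[s,x,y]/(y^2-x^3-s^7)$, so $W_V(w)\leq2c(4n-6)-\Sigma_2$. Since $|w|=cn-\Sigma_1$, we get
\[
\mu_V(w)+\frac{12}n|w|\leq8\Sigma_1-\Sigma_2-\frac{12}n\Sigma_1\leq\frac{n^2-157n+840}{2n}.
\]
The right hand side is negative for $11\leq n\leq151$. This completes the proof of Theorem \ref{counter}. \qed

\end{document}
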